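# Large-type Artin groups are residually finite and virtually poly-free

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Artin group of large type, and every Artin group with triangle-free defining graph, is residually finite and has a normally poly-free subgroup of finite index. The second statement answers a question of Bestvina for these groups.

## 1. Introduction

Let $S$ be a finite set, with labels $m_{st}=m_{ts}\in\{2,3,\dots,\infty\}$ for $s\ne t$. The Artin group $A$ has generators $S$ and a relation $sts\cdots=tst\cdots$, with $m_{st}$ letters on each side, whenever $m_{st}<\infty$. These pairs are the edges of the *defining graph*. Let $W$ be the Coxeter group and $PA=\ker(A\to W)$. The group $A$ has *large type* if all $m_{st}\ge3$.

A group is *poly-free* if it has a finite subnormal series with free quotients. It is *normally poly-free* if the terms can be chosen normal in the whole group. Bestvina [Be] asked whether Artin groups are virtually poly-free. Whether they are residually finite is another long-standing problem. These two questions motivate the work of Jankiewicz [J1, J2] and Wu–Ye [WY] on splittings of three-generator Artin groups.

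**Previous results.** Virtual poly-freeness was known for:

- several spherical and affine types (see [Wu, LR]);
- even groups of FC type [BMP] and even groups of large type [BG];
- triangle groups other than $(2,3,2k+1)$ with $k\ge3$ ([WY]; see also [JS]).

The main known cases of residual finiteness were:

- spherical groups, which are linear, and even groups of FC type [BMP];
- most triangle groups [J1, J2, Me];
- even groups whose graph has no 4-clique [JS];
- groups whose graph has no triangle and no 4-cycle with all labels 2 [Go].

Mangioni and Sisto [MS] proved the weaker Hopf property for most large-type groups without $(3,3,3)$ triangles. To my knowledge, both questions were open for the four-generator group with all labels 3.

**New results.** Let $A$ be of large type, or have triangle-free defining graph.

**Theorem A.** *The group $PA$ is normally poly-free, and $A$ has a normally poly-free subgroup of finite index.*

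**Theorem B.** *The group $A$ is residually finite, and $PA$ is residually a finite $p$-group for every prime $p$.*

**Corollary.** *The group $A$ is Hopfian, is virtually locally indicable, has finite asymptotic dimension, and satisfies the $K$- and $L$-theoretic Farrell–Jones conjectures with finite wreath products.*

The first assertion is Mal'cev's theorem. The next two follow from general properties of poly-free groups [WY, §2.1], and the last from [BKW, Theorem A]. For general large-type groups, even exactness, which is weaker than finite asymptotic dimension, is recent [BCGO].

The theorems do not cover graphs with a triangle containing a label 2. In particular, they do not settle the case $(2,3,2k+1)$.

**Method.** We cut the Salvetti complex along the walls of $W$, which exhibits $PA$ as an infinite iterated HNN extension. For Theorem A we embed all its edge groups in finitely many free-by-free quotients. These quotients are algebraically clean graphs of free groups, as in [WY, JS], and are modelled on fibre-type arrangements. For Theorem B we extend cocycles from convex subcomplexes to finite covers, by induction along the powers of the augmentation ideal of $PA$. That induction is in the spirit of Labute's mild pro-$p$ groups.

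Sections 2–7 assume large type. Section 8 treats triangle-free graphs.

## 2. Walls

We use standard facts on Coxeter groups from [AB, BB].

The Davis complex $\Sigma$ is the Cayley graph of $W$ with a $2m_{st}$-gon, called a *polygon*, attached to each finite coset $wW_{st}$. It is simply connected. Metrize each $2m$-gon as a cone made of $2m$ unit equilateral triangles. All links have girth at least $2\pi$, so $\Sigma$ is CAT(0).

The fixed set of a reflection is a *wall*. It is a convex tree that divides the vertices into two *half-spaces*. Each edge is dual to one wall, and a $2m$-gon has $m$ walls. Two distinct walls *cross* if they meet. They then meet only in the centre of one polygon. An edge path is shortest if and only if it crosses no wall twice.

We use the geometric representation, with $\langle\alpha_s,\alpha_s\rangle=2$ and $\langle\alpha_s,\alpha_t\rangle=-2\cos(\pi/m_{st})$. The directed edge $w\to ws$ has *root* $w\alpha_s$, which corresponds to the half-space containing $w$. Put
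$$\mathcal C=\{2\cos(j\pi/m): m\text{ a finite label},\ 0<j<m\}.$$
The walls of two roots $\alpha,\beta$ cross if and only if $\langle\alpha,\beta\rangle\in\mathcal C$. Indeed, this condition makes the two reflections generate a finite group, which has a fixed point. We then also say that the roots cross.

**Lemma 2.1.** *Suppose three walls pairwise cross and have no common point. Then all angles of the triangle they bound are $\pi/3$, and their roots satisfy $\langle\alpha,\beta\rangle\langle\beta,\gamma\rangle\langle\gamma,\alpha\rangle<0$.*

*Proof.* Each angle is at least $\pi/3$ and their sum is at most $\pi$, so all equal $\pi/3$. The product does not depend on the signs of the roots, so choose each half-space to contain the opposite corner. At a corner, the two sides leave the polygon through consecutive edges $\{w,ws\}$ and $\{w,wt\}$. The chosen roots are then $w\alpha_s$ and $w\alpha_t$, whose inner product is negative. ∎

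Three directions at the centre of a polygon cannot be pairwise at angle $\pi/3$. So a wall that is not a wall of a polygon $P$ crosses at most two walls of $P$. Since a wall does not cross itself, we obtain:

> **(∗)** For every wall $H$, every polygon has a wall that does not cross $H$.

A nonempty set of vertices is *convex* if it is an intersection of half-spaces. Equivalently, it contains all shortest edge paths between its elements. We identify it with the full subcomplex it spans. An edge leaving a convex subcomplex is dual to a wall missing that subcomplex.

Regard a wall as a tree whose vertices are its dual edges and whose edges are its polygons. The *carrier* of a subtree $\tau$ is the union of these cells. Removing the open cells met by $\tau$ leaves the two *sides* $\tau^-$ and $\tau^+$.

**Lemma 2.2.** *Let $K$ be convex and $H$ a wall.*

1. *$K$ is simply connected, and $H\cap K$ is empty or connected.*
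2. *Every polygon not contained in $K$ has a wall missing $K$.*
3. *Each side of a subtree $\tau\subset H$ is a convex tree. Its edges correspond bijectively to the walls that cross $H$ in $\tau$.*
4. *Suppose $H$ is dual to an edge leaving $K$. Let $K'$ be the intersection of all half-spaces containing $K$, except the one bounded by $H$. Then $H$ cuts $K'$ into $K$ and a side $\tau^+$ of $\tau=H\cap K'$.*

In (4) we call $K'$ an *expansion* of $K$ with *facet* $\tau$. The walls meeting $K'$ are $H$ and those meeting $K$.

*Proof.* (1) By Matsumoto's theorem, shortest paths with the same endpoints differ by moves across polygons. These moves stay in $K$, so $K$ is simply connected. The two parts into which $H$ cuts $K$ are convex, hence connected. If $H\cap K$ were disconnected, some loop in $K$ would cross one component exactly once. This contradicts simple connectivity.

(2) Choose a wall $H'$ separating a vertex of the polygon from $K$. If $H'$ is a wall of the polygon, we are done. Otherwise the polygon lies beyond $H'$, and so does the wall given by (∗).

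(3) A side is obtained by replacing each segment of $\tau$ across a $2m$-gon by a path of $m-1$ edges. These edges have distinct walls, because two walls cross at most once. Hence reduced paths in the side are shortest paths. No move across a polygon applies to such a path, since all walls of that polygon would cross $H$. So these are the only shortest paths between their endpoints.

(4) The part of $K'$ beyond $H$ is connected and contains $\tau^+$. Suppose it has an edge leaving $\tau^+$. The wall of that edge also meets $K$, so by (1) it crosses $H$ inside $K'$. It therefore meets $\tau^+$, contradicting the convexity of $\tau^+$. ∎

## 3. Cutting the Salvetti complex

Let $X$ be the cover of the presentation complex of $A$ with $\pi_1X=PA$. It has vertex set $W$ and directed edges $w\to ws$. For each polygon and each of its vertices, called the *source*, there is a 2-cell bounded by the two directed paths from the source to the opposite vertex.

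For $K\subset\Sigma$ convex, let $X_K$ be the part of $X$ over $K$, and put $G(K)=\pi_1X_K$. A loop $w\to ws\to w$ is a *meridian* of the wall dual to $\{w,ws\}$. By Lemma 2.2(1), the meridians normally generate $G(K)$. If $K$ is a tree, then $G(K)$ is free.

**Lemma 3.1.** *Let $\mathcal P$ be a set of walls meeting a convex subcomplex $K$, no two of which cross in $K$. They cut $K$ into convex pieces $\Omega$, with a dual tree. Then $X_K$ is a graph of spaces over this tree with every edge doubled, and its vertex spaces are the $X_\Omega$.*

*For $H\in\mathcal P$ and $\tau=H\cap K$, both edge spaces are attached by homotopy equivalences onto $X_{\tau^-}$ and $X_{\tau^+}$. The two resulting isomorphisms $G(\tau^-)\to G(\tau^+)$ send each meridian to a conjugate of a meridian of the same wall.*

*Proof.* Consider the 2-cells over polygons of $\tau$ whose source lies in $\tau^-$. Each has two edges dual to $H$, both directed from $\tau^-$ to $\tau^+$. View the cell as a *rectangle* with these as its vertical sides. These rectangles and directed edges form a product $Z\times[0,1]$. The graph $Z$ is obtained from $\tau$ by replacing the segment across each $2m$-gon by $m$ parallel edges.

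In one polygon, let $p_1,\dots,p_m$ be the vertices on $\tau^-$, with directed edges $u_j:p_j\to p_{j+1}$ and $d_j:p_{j+1}\to p_j$. The rectangle with source $p_i$ has bottom
$$\zeta_i=d_1^{-1}\cdots d_{i-1}^{-1}\,u_i\cdots u_{m-1}.\tag{1}$$
Thus $\zeta_i\zeta_{i+1}^{-1}$ is the meridian $u_id_i$ conjugated by $d_1^{-1}\cdots d_{i-1}^{-1}$. These $m-1$ loops form a basis of the fundamental group of the doubled path. Gluing along $\tau$ shows that $Z\to X_{\tau^-}$ is a homotopy equivalence.

The same computation applies to the tops, where the corresponding loop is a conjugate of the meridian of the opposite edge. The cells with source in $\tau^+$ give the second edge space. ∎

The computation and Lemma 2.2(1) also show that meridians of the same wall are homologous in $X_K$.

For an expansion $K\subset K'$ with facet $\tau$, the lemma gives
$$G(K')=\langle G(K),t\mid t\,\iota(e)\,t^{-1}=\iota(\eta(e)),\ e\in E\rangle.\tag{2}$$
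Here $E=G(\tau^-)$, $\eta\in\operatorname{Aut}E$, and $\iota:E\to G(K)$ is induced by inclusion. This is an HNN extension once $\iota$ is known to be injective.

## 4. Poly-freeness

For a set $B$ of walls, let $N_B\lhd PA$ be the normal closure of the meridians of the walls outside $B$.

A pair $\mathcal P\subset B$ is *fibred* if no two walls of $\mathcal P$ cross, and every polygon with two walls in $B$ has a wall in $\mathcal P$. The pair *covers* a subtree $\tau\subset H$ if $H\in\mathcal P$ and $B$ contains every wall that crosses $H$ in $\tau$. An object is *periodic* if it is invariant under a finite-index subgroup of the acting group.

**Lemma 4.1.** *If $\mathcal P\subset B$ is fibred, then $PA/N_{\mathcal P}$ and $N_{\mathcal P}/N_B$ are free. If the pair covers $\tau$, then $G(\tau^\pm)\to PA/N_B$ is injective.*

*Proof.* Write $\bar G(K)$ for $G(K)$ modulo the meridians of walls outside $B$. Cut $\Sigma$ along $\mathcal P$ and let $\Omega$ be a piece. No two walls of $B$ cross in $\Omega$, so we may cut $\Omega$ along them. All the resulting vertex groups die in $\bar G(\Omega)$, which is therefore the fundamental group of the doubled dual tree.

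The same holds for any convex $K\subset\Omega$, whose dual tree is a subtree. Hence $\bar G(K)$ embeds as a free factor of the free group $\bar G(\Omega)$.

By Lemma 3.1, $PA/N_B$ is thus a graph of free groups in which each edge group is a free factor of both adjacent vertex groups. If the pair covers $\tau$, then $G(\tau^\pm)=\bar G(\tau^\pm)$ embeds in a vertex group.

The group $PA/N_{\mathcal P}$ is the fundamental group of the underlying graph, so it is free. The kernel $N_{\mathcal P}/N_B$ is a tree of groups with the same free-factor property. Adding one vertex at a time shows that it is free. ∎

**Lemma 4.2.** *There is a sequence of expansions $\{1\}=K_0\subset K_1\subset\cdots$ exhausting $\Sigma$ with the following property. Each facet either has at most two polygons, or lies in a coset $wW_{stu}$ with $m_{st}=m_{tu}=m_{su}=3$.*

*Proof.* List the walls $H_1,H_2,\dots$ in order of nondecreasing word length $\ell$ of their reflections. Let $K_i$ be the intersection of the half-spaces that contain $1$ and are bounded by some $H_j$ with $j>i$.

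The reflection in $H_i$ has a reduced expression $s_1\cdots s_k\cdots s_1$. The walls separating $1$ from $s_1\cdots s_{k-1}$ have shorter reflections. So $H_i$ is dual to an edge leaving $K_{i-1}$, and $K_i$ is the corresponding expansion.

Let $D(c)=\{s\in S:\ell(cs)<\ell(c)\}$. This set generates a finite group, so $|D(c)|\le2$. If $D(c)=\{t,u\}$, then $c$ is the top, that is, the longest element, of the polygon $cW_{tu}$. We claim that
$$D(c)=\{t,u\}\quad\Longrightarrow\quad D(ct)=\{u\}.\tag{3}$$
Take a shortest counterexample, so that $D(ct)=\{u,s\}$ with $s\notin\{t,u\}$. Then $D(ctu)$ contains $s$, and it contains $t$ because $m_{tu}\ge3$. So $ct$ is a shorter counterexample. This proves (3).

Let $P=bW_{st}$ be a polygon of the facet $\tau=H_i\cap K_i$, with bottom $b$. Then $H_i$ is the last wall of $P$ in our list. For a positive root $\beta$ with reflection $r_\beta$, the inequality $\ell(xr_\beta)>\ell(x)$ is equivalent to $x\beta>0$. The positive roots of $P$ are the roots that are nonnegative combinations of $b\alpha_s$ and $b\alpha_t$. Hence $\ell$ is strictly increasing for the Bruhat order of the dihedral group generated by $bsb^{-1}$ and $btb^{-1}$. In particular, $bstsb^{-1}$ is longer than both generators. So $H_i$ is not dual to an edge of $P$ at $b$.

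Let $\{c,cs\}$ be dual to $H_i$, with $\ell(c)<\ell(cs)$. We have shown that if $cW_{st}$ is a polygon of $\tau$, then $t\in D(c)$. Thus $\tau$ is a path. If $cW_{st}$ and $cW_{su}$ both belong to $\tau$, then (3) shows that $ct$ is the bottom of $cW_{st}$ and that $D(ct)=\{u\}$.

Now suppose $P=bW_{st}$ is an interior polygon of the path. Apply the last observation to both of its edges dual to $H_i$. For a single $u$ we get
$$D(b)=\{u\},\qquad D(bs)=\{s,u\},\qquad D(bt)=\{t,u\}.$$
So $P$ and its two neighbours lie in $bW_{stu}$. The edges $\{bs,bst\}$ and $\{bt,bts\}$ are opposite in $P$, so $m_{st}=3$.

Since $m_{su},m_{tu}\ge3$, we have $D(bu)=\{s,t\}$. By (3), $D(bus)=\{t\}$. Hence $bW_{su}$ has bottom $bus$ and top $bs$, so $m_{su}=3$. Likewise $m_{tu}=3$. Two adjacent polygons lie in a unique coset of rank three, so the whole path lies in $bW_{stu}$. ∎

Let $R\subset\mathbb R$ be the ring generated by $\mathcal C$ and the ratios $\sin(j\pi/m)/\sin(k\pi/m)$, where $m$ is a finite label and $0<j,k<m$. All roots lie in $R^S$. Since $R$ is finitely generated, any finite subset injects into a finite quotient ring $R/\mathfrak a$. The kernel of the action of $W$ on $(R/\mathfrak a)^S$ is a *congruence subgroup*.

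**Lemma 4.3.** *There is a finite $W$-invariant family of periodic fibred pairs such that each facet in Lemma 4.2 is covered by one of them.*

*Proof.* We first construct fibred pairs that need not be periodic.

Suppose $\tau\subset H$ has at most two polygons. If a wall of the first polygon crosses a wall of the second away from $H$, both make angle $\pi/3$ with the segment between the centres. So there is at most one such crossing on each side of $H$. At each such crossing, use (∗) to choose a wall that does not cross $H$. Let $\mathcal P$ consist of $H$ and the chosen walls. Let $B$ consist of $\mathcal P$ and the walls of the polygons of $\tau$. This pair is fibred and covers $\tau$.

If $\tau$ lies in a $(3,3,3)$ coset, let $B$ be the set of walls of that coset. They form the three parallel classes of the triangular tiling. Let $\mathcal P$ be the class of $H$. This pair is also fibred and covers $\tau$.

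Up to the action of $W$, finitely many pairs suffice. It remains to enlarge each to a periodic fibred pair, whose $W$-orbit is then finite. In both cases the roots of $B$ have only finitely many inner products. Choose $\mathfrak a$ so that the set consisting of these numbers and $\mathcal C\cup\{\pm2\}$ injects into $R/\mathfrak a$.

For any choice of integers $0<k_{st}<m_{st}$ on the edges of the defining graph, replacing $\pi/m_{st}$ by $k_{st}\pi/m_{st}$ in the bilinear form gives a representation of $W$ over $R$. In it, $(st)^j$ has trace $|S|-2+2\cos(2\pi jk_{st}/m_{st})$.

These traces distinguish nontrivial rotations of polygons of different sizes. Indeed, the larger label is at least 4, so we may vary its $k$ through $1,2,3$ while fixing the others, and $\cos\theta=\cos2\theta=\cos3\theta$ forces $\theta\in2\pi\mathbb Z$. Let $W_0$ be the common kernel of all these representations modulo $\mathfrak a$.

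Let $\mathcal P'$ be the set of walls having a root congruent modulo $\mathfrak a$ to a root of a wall in $\mathcal P$. Put $B'=\mathcal P'\cup W_0B$. Both sets are $W_0$-invariant. No two walls of $\mathcal P'$ cross, by the choice of $\mathfrak a$.

Suppose $w\alpha$ and $w'\beta$ cross in a polygon $P'$, where $w,w'\in W_0$ and $\alpha,\beta$ are roots of $B$. Then $\langle\alpha,\beta\rangle=\langle w\alpha,w'\beta\rangle$, so $\alpha$ and $\beta$ cross in a polygon $P$. Comparing traces of the two products of reflections shows that $P$ and $P'$ have the same size. The polygon $P$ has a wall in $\mathcal P$, with a root $x\alpha+y\beta$ where $x,y\in R$. Then $x\,w\alpha+y\,w'\beta$ is a congruent root of $P'$. Hence $\mathcal P'\subset B'$ is fibred. ∎

**Proof of Theorem A in large type.** Let $(\mathcal P_j\subset B_j)_{1\le j\le r}$ be this family, and put $N=\bigcap_jN_{B_j}$. By Lemma 4.1, the group $E$ of each expansion injects into $PA/N$. So every step (2) is an HNN extension, and $PA$ is the increasing union of the $G(K_i)$.

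The group $N\cap G(K_i)$ acts on the Bass–Serre tree of the $i$-th step with trivial edge stabilizers. It is therefore the free product of $N\cap G(K_{i-1})$, some conjugates of that group, and a free group. By induction each $N\cap G(K_i)$ is free, and each is a free factor of the next. Hence $N$ is free.

By Lemma 4.1, the series
$$PA\supset N_{\mathcal P_1}\supset N_{B_1}\supset N_{B_1}\cap N_{\mathcal P_2}\supset N_{B_1}\cap N_{B_2}\supset\cdots\supset N\supset1$$
has free quotients.

The group $W$ virtually embeds in a right-angled Artin group [HaW], and right-angled Artin groups are normally poly-free [Wu]. Choose a normally poly-free finite-index subgroup of $W$ preserving every $\mathcal P_j$ and $B_j$. Its preimage in $A$ normalizes the series above, so it is normally poly-free. ∎

## 5. Walls in finite quotients

A subset of a group is *separable* if it is closed in the profinite topology. The next proposition collects the outside results needed for Theorem B.

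**Proposition 5.1.** *Every product of finitely many subgroups of $W$, each of finite index in a wall stabilizer, is separable.*

*Proof.* No two generators commute, so Caprace's criterion [Ca] shows that $W$ is hyperbolic relative to virtually abelian subgroups. A wall stabilizer acts cocompactly on its wall, which is convex. It is therefore finitely generated and undistorted, hence relatively quasiconvex [Hr].

It follows from [HrW] that the proper action of $W$ on the cube complex dual to its walls, the Niblo–Reeves complex, is cosparse. This action is virtually special [HaW]. Wise proved that in a virtually sparse special group that is hyperbolic relative to virtually abelian subgroups, every relatively quasiconvex subgroup is separable ([Wi, Chapter 15]; see also [HuW, §5]).

Finally, Minasyan and Mineh [MM, Theorem 1.8] proved the following. If a finitely generated group is hyperbolic relative to virtually abelian subgroups, and its finitely generated relatively quasiconvex subgroups are separable, then so is every finite product of them. ∎

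There are finitely many $W$-orbits of pairs of distinct roots whose walls have intersecting carriers. So some torsion-free subgroup $W_*$ of finite index in a congruence subgroup has the following property: if $w\in W_*$ and $w\alpha\ne\alpha$, then the walls of $\alpha$ and $w\alpha$ have disjoint carriers.

A *level* is a finite-index normal subgroup of $W$ contained in $W_*$. A level acts freely on polygons, and never sends a root to its negative or to a root that crosses it.

**Lemma 5.2.**

1. *Let $C,C'$ have finite index in wall stabilizers, and let $\alpha,\beta$ be roots with $C\alpha\cap C'\beta=\emptyset$. Then $W_1C\alpha\cap W_1C'\beta=\emptyset$ for some level $W_1$.*
2. *Every level $W_0$ contains a level $W_1$ with the following property. Let $\beta_1,\beta_2$ be equal or crossing roots. Let $\gamma_1,\gamma_2$ be roots in one $W_1$-orbit, with $\gamma_i$ crossing $\beta_i$. Then the orbits $\operatorname{Stab}_{W_0}(\beta_1)\gamma_1$ and $\operatorname{Stab}_{W_0}(\beta_2)\gamma_2$ intersect.*

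*Proof.* (1) We may assume $\beta=g\alpha$ for some $g\in W$. The hypothesis says that $1\notin C'g\operatorname{Stab}(\alpha)C$. This set is separable, so some level misses it.

(2) Up to $W$ there are finitely many pairs $(\beta_1,\beta_2)$. The roots crossing $\beta_i$ form finitely many $\operatorname{Stab}_{W_0}(\beta_i)$-orbits. Apply (1) to each disjoint pair of these orbits. ∎

Call $K$ *admissible* if it is a finite convex subcomplex or a side of an entire wall.

**Lemma 5.3.** *Let $K$ be admissible and $W_0$ a level. There is a level $W_1$ such that every polygon not contained in a $W_0$-translate of $K$ has a wall none of whose $W_1$-translates meets $K$.*

*Proof.* We may shrink $W_0$. In each case we do so first, and then take $W_1$ from Lemma 5.2(2).

*Suppose $K$ is finite.* Let $\mathcal W$ be the set of walls meeting $K$. Let $\mathcal W^+$ consist of $\mathcal W$ and all walls of polygons in which two members of $\mathcal W$ cross. Both sets are finite. By passing to a congruence subgroup, arrange that distinct walls of $\mathcal W^+$ lie in distinct $W_0$-orbits. Arrange also that $W_0$-translates of two members of $\mathcal W$ cross only if those members cross.

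Suppose all walls of a polygon $P$ lie in $W_1\mathcal W$. After translating by $W_1$, two of them are $wH_1$ and $H_2$, with $H_i\in\mathcal W$ and $w\in W_1$. Then $H_1$ and $H_2$ cross in a polygon $P_0$. Lemma 5.2(2) with $\beta_1=\beta_2$ gives $wH_1=cH_1$ for some $c\in W_0$ fixing $H_2$. So $P=cP_0$. All walls of $P_0$ lie in $\mathcal W^+\cap W_0\mathcal W=\mathcal W$. By Lemma 2.2(2), $P_0\subset K$.

*Suppose $K$ is a side of a wall $H$, with root $\gamma$.* The walls meeting $K$ are those that cross $H$. Take $W_0$ inside the congruence subgroup of an ideal $\mathfrak a$ that contains none of the nonzero numbers $a_1+a_3-\kappa a_2$ with $a_i,\kappa\in\mathcal C$.

Suppose, for a contradiction, that every wall of a $2m$-gon $P$ crosses a $W_1$-translate of $H$. Then no wall of $P$ lies in $W_0H$. Put $\kappa=2\cos(\pi/m)>0$, and take consecutive roots $\beta_1,\beta_2,\beta_3$ of $P$. They satisfy
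$$\beta_1+\beta_3=\kappa\beta_2,\qquad\langle\beta_1,\beta_2\rangle=\langle\beta_2,\beta_3\rangle=\kappa.$$
Choose $\gamma_i\in W_1\gamma$ crossing $\beta_i$, and let $a_i=\langle\gamma_i,\beta_i\rangle\in\mathcal C$. Since $a_i\equiv\langle\gamma,\beta_i\rangle \pmod{\mathfrak a}$, we get $a_1+a_3=\kappa a_2$.

By Lemma 5.2(2), some $\gamma'\in W_0\gamma$ satisfies both $\langle\gamma',\beta_1\rangle=a_1$ and $\langle\gamma',\beta_2\rangle=a_2$. Its wall is not a wall of $P$, so Lemma 2.1 gives $a_1a_2<0$. Likewise $a_2a_3<0$. This contradicts $a_1+a_3=\kappa a_2$. ∎

From now on, fix a prime $p$. Cochains have coefficients in $\mathbb F_p$.

**Lemma 5.4.** *Let $K$ be admissible. A $W$-periodic 1-cochain $\varphi$ on $X$ that is closed on $X_K$ agrees on $X_K$ with a $W$-periodic cocycle on $X$.*

*Proof.* Any function $\lambda$ on roots defines a cocycle on $X$, because the two directed paths bounding a 2-cell have the same roots.

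Suppose $K$ is a side of $H$. Then the edges of $X_K$ have distinct roots, so $\varphi$ defines a function $\lambda$ on these roots. It is invariant under a finite-index subgroup of $\operatorname{Stab}(H)$, which has finitely many orbits on them. By Lemma 5.2(1), $\lambda$ extends to a periodic function on all roots.

Suppose $K$ is finite. Meridians generate $H_1(X_K)$, and meridians of the same wall are homologous. So $\varphi=\lambda+\delta f$ on $X_K$, where $\lambda$ is defined on finitely many roots and $f$ on finitely many vertices. Both extend periodically, using a congruence subgroup. ∎

## 6. Extending cocycles

Let $\tilde X$ be the universal cover of $X$. The group $A$ acts freely on its cells. Let $I$ be the augmentation ideal of $\mathbb F_p[PA]$. A cochain $\varphi$ on $\tilde X$ has *degree at most $n$* if $\varphi(a\tilde x)=0$ for all $a\in I^{n+1}$ and all cells $\tilde x$.

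Let $C^i_n$ be the space of $A$-periodic $i$-cochains of degree at most $n$, so that $C^i_{-1}=0$. These spaces are preserved by $A$, by $\delta$, and by restricting the support to the cells over a $W$-periodic set. We need two further facts.

**Integration.** *Every cocycle $\varphi\in C^1_n$ equals $\delta f$ for some $f\in C^0_{n+1}$.*

A primitive $f$ exists because $\tilde X$ is simply connected. The stabilizer of $\varphi$ changes $f$ by constants, so a subgroup of index at most $p$ in it fixes $f$. For $a\in I^{n+1}$, the function $\tilde x\mapsto f(a\tilde x)$ has zero coboundary, so it is constant. Hence $f$ has degree at most $n+1$.

**Symbols.** Let $\varphi\in C^i_n$, and let $\tilde x$ lie over a cell $x$ of $X$. The functional $a\mapsto\varphi(a\tilde x)$ on $I^n/I^{n+1}$ depends only on $x$. This defines a cochain $\sigma\varphi$ on $X$ with values in $(I^n/I^{n+1})^*$. We have $\sigma\delta=\delta\sigma$, and $\sigma\varphi=0$ if and only if $\varphi\in C^i_{n-1}$.

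**Proposition 6.1.** *The following statements hold for all $n\ge0$.*

**(E$_n$)** *If $K$ is admissible and $\varphi\in C^1_n$ is closed over $K$, then $\varphi$ agrees over $K$ with a cocycle in $C^1_n$.*

**(D$_n$)** *Let $\mathcal O$ be an orbit of walls under a level $W_1$. If $c\in C^2_n$ is supported over polygons having a wall in $\mathcal O$, then $c=\delta b$ for some $b\in C^1_{n+1}$ supported over edges dual to $\mathcal O$.*

*Proof.* The statement (D$_{-1}$) is trivial. We prove (D$_{n-1}$) ⇒ (E$_n$) ⇒ (D$_n$).

*Step 1: making the symbol closed.* Let $K$ and $\varphi$ be as in (E$_n$). Let $A_1\lhd A$ have finite index and fix $\varphi$. Let $U$ be the finite-dimensional space of functions on $PA/(PA\cap A_1)$ that vanish on $I^{n+1}$, and let $V$ be its image in $(I^n/I^{n+1})^*$.

The symbol $\sigma\varphi$ takes values in $V$. It is invariant under the image of $A_1$ in $W$, because conjugation by $A_1$ is trivial on $PA/(PA\cap A_1)$. Lemma 5.4, applied to each coordinate, gives a periodic $V$-valued cocycle $z$ that agrees with $\sigma\varphi$ on $X_K$.

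Choose a level $W_2$ that fixes $z$ and lies in the image of $A_1$. Let $A_2$ be its preimage in $A_1$. For each $W_2$-orbit of edges of $X$, choose a representative $e$, a lift $\tilde e$, and an element $u_e\in U$ mapping to $(z-\sigma\varphi)(e)$. Take $u_e=0$ when this value is zero. Define
$$\theta(ag\tilde e)=u_e(g)\qquad(a\in A_2,\ g\in PA).$$
This is well defined and $A_2$-invariant. Moreover $\theta(ga\tilde e)=u_e(a^{-1}ga)=u_e(g)$. So $\theta\in C^1_n$ has symbol $z-\sigma\varphi$ and vanishes over $K$.

Hence $\varphi'=\varphi+\theta$ agrees with $\varphi$ over $K$, and $c=\delta\varphi'$ lies in $C^2_{n-1}$.

*Step 2: (D$_{n-1}$) implies (E$_n$).* The cochain $c$ vanishes over $K$, and hence over $W_0K$ for some level $W_0$. Take $W_1$ from Lemma 5.3. For each polygon that has a wall none of whose $W_1$-translates meets $K$, choose such a wall, $W_1$-equivariantly.

Sorting polygons by the orbit of the chosen wall writes $c$ as a finite sum of cochains $c_{\mathcal O}\in C^2_{n-1}$. By (D$_{n-1}$), $c_{\mathcal O}=\delta b_{\mathcal O}$ with $b_{\mathcal O}\in C^1_n$ supported over edges dual to $\mathcal O$. No such edge lies in $K$. So $\varphi'-\sum b_{\mathcal O}$ is the required cocycle.

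*Step 3: (E$_n$) implies (D$_n$).* Let $\mathcal O$, $W_1$ and $c$ be as in (D$_n$). The roots of $\mathcal O$ form two orbits $\pm W_1\alpha$, which we treat separately. So assume that $c$ is supported on lifts of the rectangles of Lemma 3.1 whose vertical edges have roots in $W_1\alpha$. Orient each rectangle along its bottom. The bottoms lie over the $W_1$-translates of one side $K$ of the wall of $\alpha$. Distinct translates are disjoint.

We first find $\varphi\in C^1_n$ with
$$\varphi(\text{bottom of }\rho)=c(\rho)\tag{4}$$
for every lifted rectangle $\rho$. Number the vertices in (1) $W_1$-equivariantly. Put $\varphi=0$ except on the lifts of $d_{m-1},u_{m-1},\dots,u_1$. Equation (4) for the lifts of $\zeta_m,\zeta_{m-1},\dots,\zeta_1$ determines these values successively. This procedure is linear and commutes with the preimage of $W_1$ in $A$, which contains $PA$. So it preserves periodicity and degree.

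A side contains no polygons, so $\varphi$ is closed over each translate of $K$. By (E$_n$) and integration, over each translate it has a primitive belonging to $C^0_{n+1}$.

Take a finite-index subgroup of $A$ that fixes $\varphi$ and maps into $W_1$. It has finitely many orbits on the translates. So all the primitives can be chosen invariant under one smaller finite-index normal subgroup of $A$. We can then use a single primitive for each of the finitely many orbits of that smaller subgroup. Pasting gives $f\in C^0_{n+1}$ with $\delta f=\varphi$ over every translate of $K$.

Put $b(e)=f(\text{initial vertex of }e)$ if the root of $e$ lies in $W_1\alpha$, and $b(e)=0$ otherwise. On one of our rectangles, $\delta b$ is the difference of the values of $f$ at the two ends of the bottom. By (4) this equals $c$. On all other 2-cells both cochains vanish. ∎

## 7. Residual finiteness

Let $\mathcal N$ be the set of finite-index normal subgroups $A_1\lhd A$ for which $PA/(PA\cap A_1)$ is a $p$-group. It is closed under finite intersections and contains the preimages of all levels.

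A cochain lies in some $C^i_n$ if and only if it is fixed by a member of $\mathcal N$. In one direction, the augmentation ideal of a finite $p$-group is nilpotent. In the other, $PA$ acts unipotently on the finite-dimensional span of the $A$-translates of the cochain.

**Proposition 7.1.** *Let $K$ be finite and convex, and let $q$ be a homomorphism from $G(K)$ to a finite $p$-group. Then $\ker q$ contains the preimage in $G(K)$ of some member of $\mathcal N$.*

*Proof.* Let $A_1\in\mathcal N$ have preimage $L\subset G(K)$, and suppose $q(L)\ne1$. It suffices to find a member of $\mathcal N$ whose preimage has smaller image under $q$. Choose a nonzero homomorphism $\chi:L\to\mathbb F_p$ that factors through $q(L)$.

Choose a level $W_1$ with $wK\cap K=\emptyset$ for all $w\in W_1\setminus\{1\}$. Intersect $A_1$ with the preimage of $W_1$, which does not change $L$. Now the preimage of $X_K$ in $(PA\cap A_1)\backslash\tilde X$ embeds in $A_1\backslash\tilde X$. One of its components has fundamental group $L$. Represent $\chi$ by a cocycle on that component, extend it by zero, and pull back to $\tilde X$. The result lies in some $C^1_n$ and is closed over $K$.

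By (E$_n$) and integration, it equals $\delta f$ over $K$, where $f$ is fixed by some $A_2\in\mathcal N$ with $A_2\subset A_1$. A loop in $X_K$ that maps to $a\in A_2$ lifts to a path from a vertex $\tilde x$ to $a\tilde x$. The value of $\chi$ on this loop is $f(a\tilde x)-f(\tilde x)=0$. So the preimage of $A_2$ lies in $\ker\chi$. ∎

If $K_1\subset K$ are finite and convex, then $G(K_1)\to PA$ factors through $G(K)$. Proposition 7.1 therefore gives:

> **(∗∗)** The pro-$p$ topology of $G(K_1)$ is the pullback of the pro-$p$ topology of $G(K)$.

**Proposition 7.2.** *If $K_1\subset K$ are finite and convex, then $G(K_1)\to G(K)$ is injective, with image closed in the pro-$p$ topology. In particular, $G(K)$ is residually a finite $p$-group.*

*Proof.* The last assertion is the case where $K_1$ is a vertex. We induct on the number of walls meeting $K$, and may assume $K_1\ne K$.

Expanding repeatedly along edges of $K$ leads from $K_1$ to $K$. Let $K^-\subset K$ be the last expansion, with facet $\tau$. Both $K_1$ and $\tau^-$ are convex subcomplexes of $K^-$. By induction, $G(K_1)$ and $E=G(\tau^-)$ are closed subgroups of $G(K^-)$. So (2) is an HNN extension, and $G(K^-)$ embeds in $G(K)$. By (∗∗), it remains to show that $G(K^-)$ is closed in $G(K)$.

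Let $g=g_0t^{\epsilon_1}g_1\cdots t^{\epsilon_k}g_k$ be a reduced word with $k\ge1$. Since $E$ is closed in $G(K^-)$, (∗∗) gives a finite $p$-quotient $q:G(K)\to Q$ such that $q(g_i)\notin q(E)$ whenever $g_i\notin E$.

Let $\hat G$ be the HNN extension of $q(G(K^-))$ along $q(E)$, with the stable letter acting as $q(t)$ does. Then $q$ factors as $G(K)\to\hat G\to Q$. The image of $g$ in $\hat G$ is reduced, so it lies outside the vertex group.

The kernel of $\hat G\to Q$ acts freely on the Bass–Serre tree. It is therefore a finitely generated free normal subgroup of $p$-power index. So $\hat G$ is residually a finite $p$-group, and its finite vertex group is closed. Hence $g$ is not in the closure of $G(K^-)$. ∎

**Proof of Theorem B in large type.** An element of $A\setminus PA$ survives in a finite quotient of the linear group $W$. A nontrivial element of $PA$ is the image of a nontrivial element of $G(K)$ for some finite convex $K$. By Propositions 7.2 and 7.1, it lies outside some member of $\mathcal N$. This proves both assertions. ∎

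## 8. Triangle-free graphs

Now let the defining graph be triangle-free, with label 2 allowed. Subdivide each $2m$-gon into $2m$ unit squares. Then $\Sigma$ is CAT(0), and walls cross at angles at least $\pi/2$. So three pairwise crossing walls always have a common point. This gives (∗), and hence Lemmas 2.2, 3.1 and 4.1.

The group $W$ has no irreducible affine standard parabolic subgroup of rank at least three. So it acts cocompactly on its Niblo–Reeves complex [CM]. The action is virtually special [HaW]. Wall stabilizers are hyperplane stabilizers, so they and their finite-index subgroups are convex-cocompact. Shepherd [Sh, Theorem 1.1] proved that, for a virtually special action, every finite product of convex-cocompact subgroups is separable. This gives Proposition 5.1 and Lemma 5.2.

Take levels $W_1\subset W_0$ as in Lemma 5.2(2). Suppose two walls of a polygon $P$ cross $W_1$-translates of a wall $H$. Then a single $W_0$-translate of $H$ crosses both, and it must pass through the centre of $P$. Thus:

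> **(†)** If two walls of $P$ cross walls in $W_1H$, then $P$ has a wall in $W_0H$.

A wall in $W_0H$ crosses no wall in $W_1H$, so (†) proves Lemma 5.3 for sides. The rest of Sections 5–7 applies unchanged and proves Theorem B.

For Theorem A, put $\mathcal P=W_0H$, and let $B$ consist of $\mathcal P$ and all walls that cross a wall in $W_1H$. By (†), this is a periodic fibred pair covering the entire wall $H$. As $H$ varies, only finitely many such pairs occur, and they form a $W$-invariant family. The exhaustion by expansions at the start of the proof of Lemma 4.2 does not use large type. So the proof of Theorem A in Section 4 applies with this family. ∎
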